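# The chemical distance exponent of critical planar percolation is at most 127/96

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in critical planar Bernoulli percolation every cluster in a box of size $n$ has chemical diameter at most $n^{127/96+o(1)}$, in every $L^p$. The best previous bound for the shortest crossing was $n^{4/3-\sigma}$, with an unspecified $\sigma>0$. The new exponent is the average of the cluster dimension $91/48$ and the pivotal dimension $3/4$.

## 1. Introduction

Consider critical percolation in $\Lambda_n=[-n,n]^2$. Let $\mathcal H_n$ be the event that there is an open left–right crossing, and let $S_n$ be the length of the shortest one. Determining the growth of this distance is Problem 3.3 in Schramm's list [Sch].

**Previous results.** Comparison with the lowest crossing [KZ, MZ] gives $E[S_n\mid\mathcal H_n]\le Cn^2\pi_3(n)$, where $\pi_3(n)=n^{-2/3+o(1)}$ is the three-arm probability. Damron, Hanson and Sosoe [DHS] improved this to
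$$E[S_n\mid \mathcal H_n]\le Cn^{2-\sigma}\pi_3(n)\qquad\text{for some unspecified }\sigma>0. \tag{1}$$
Sosoe and Reeves [SR] proved the radial analogue, and Reeves [R] extended (1) to the random-cluster model with $1\le q\le4$.

Đanković, Markering, Miller and Yuan [DMMY] recently proved that $E[S_n\mid\mathcal H_n]=n^{d_{\min}+o(1)}$ on the triangular lattice, where $d_{\min}$ is the scaling exponent of the geodesic CLE$_6$ metric. The bounds recorded there are $1<d_{\min}<4/3$, from [AB] and [DHS]. Simulations give $d_{\min}\approx1.131$. To my knowledge, no explicit upper bound below $4/3$ was known.

**The new result.** We treat two models at parameter $1/2$:

- (T) site percolation on the triangular lattice;
- (S) bond percolation on $\mathbb Z^2$, that is, the critical random-cluster model with $q=1$.

Let $D_n$ be the largest finite graph distance in the open subgraph of $\Lambda_n$, and put
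$$\beta=\frac12\Big(\frac{91}{48}+\frac34\Big)=\frac{127}{96}.$$

**Theorem 1.** *In both models, for every $p\ge1$ and $\varepsilon>0$ there is a constant $C$ such that*
$$\|D_n\|_{L^p}\le Cn^{\beta+\varepsilon}\qquad\text{for all }n\ge1 .$$

In particular, (1) holds for **every $\sigma<1/96$**, and $d_{\min}\le127/96$. The bound holds for all connected pairs of points at once, and $P(D_n>n^{\beta+\varepsilon})$ decays faster than any power of $n$. By Hölder's inequality, the bound survives conditioning on any event of probability at least $n^{-C}$. It therefore also improves the radial bound of [SR].

**Scope.** For (T), all inputs are published. For (S), conformal invariance is taken from the recent preprint [OAI], so that case depends on the preprint. Theorem 1 improves the theorem of [R] at $q=1$. I prove nothing for $q>1$, because the argument uses independence.

**Method.** We do not shorten the lowest crossing. Instead we grow a chemical ball level by level. The main new estimate, Proposition 2, says roughly that a level of size $v_k$ contains at least $c/v_k$ pivotal points in conditional expectation. Hence
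$$\sum_k 1/v_k\lesssim n^{3/4},\qquad \sum_k v_k\lesssim n^{91/48},$$
and Cauchy–Schwarz bounds the number of levels by $n^\beta$. Conformal invariance holds only in the limit, so we run this argument with mesoscopic discs and iterate over scales.

Studying the front of a chemical ball by conformal methods was suggested by work of Ding and Li [DL] on the free field. Proposition 2 extends the classical translation argument for the half-plane three-arm exponent. The translation is replaced by a holomorphic flow adapted to the front.

## 2. Conventions and inputs

As in [SS], we view both models as independent colourings of a periodic tiling by convex polygons, with three tiles at each vertex. In (T) the tiles are hexagons. In (S) there is a random octagon for each edge, an always open square for each vertex, and an always closed square for each face. Distances along chains of adjacent open tiles agree with chemical distances up to a factor $2$.

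Tiles contain their boundaries. An *open path* is a continuous path in the union of the open tiles, and $X\leftrightarrow Y$ means that such a path joins $X$ to $Y$. The *mesh* $\delta$ is the largest tile diameter. All estimates are uniform over translations of the tiling.

Write $B(z,r)$ for the closed disc. We use three kinds of crossing data.

- $\mathcal A_1(z;r,R)$ is the event that an open path crosses $\{r\le|\cdot-z|\le R\}$.
- $\mathcal A_4(z;r,R)$ is the alternating four-arm event: there are two open crossings that are not joined by an open path in this annulus. Both arm events are certain if $R\le r$.
- $K(z,r)$ is the maximal number of tile-disjoint open chains from $B(z,r)$ to the complement of $B(z,2r)$.

We use the following known results.

**(I1) RSW, Harris and BK** [G]. In particular, for $R\ge r\ge C\delta$, an arm of either colour from radius $r$ to radius $R$ has probability at most $C(r/R)^c$. Also $P(K(z,r)\ge k)\le e^{-ck}$.

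**(I2) Arm exponents** [LSW, SW]. Put $\alpha_1=5/48$ and $\alpha_4=5/4$. For $\eta>0$ and $\delta\le r\le R$,
$$P(\mathcal A_i(z;r,R))\le C_\eta(r/R)^{\alpha_i-\eta}.$$

**(I3) Conformal invariance.** Let $A\subset\partial\mathbb D$ be a finite union of nondegenerate closed arcs. Let $\gamma\subset\mathbb D$ be an analytic Jordan curve around $0$. Suppose that $f_n$ are conformal maps from a fixed neighbourhood of $\overline{\mathbb D}$ into the sphere, with $f_n(0)=\infty$, converging uniformly to a conformal map. If $\delta_n\to0$, then
$$P\big(f_n(A)\leftrightarrow f_n(\gamma)\text{ in }f_n(\overline{\mathbb D})\big)\longrightarrow\Pi(A,\gamma),$$
where the limit depends only on $A$ and $\gamma$.

For (T), statement (I3) is a standard form of the conformal invariance of the full scaling limit [Sm, CN]. See [GPS, §§2.3–2.4] for the passage from loops to crossing and arm events, and [GMQ] for invariance under inversion.

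For (S), [OAI, Theorem 1.1(ii)] states that the full collection of interface loops converges to the same limit, nested whole-plane CLE$_6$. The passage from loops to crossing events uses only RSW-type estimates, valid on both lattices. Limiting crossing probabilities are thus the same in the two models. This gives (I3) and, by submultiplicativity, (I2).

## 3. A boundary with few open arcs has pivotal arcs

An *$R$-domain* $(U;J_1,\dots,J_m)$ consists of:

- a Jordan domain $U\ni\infty$ made of tiles, with $B(0,1)\subset U^c\subset B(0,R/2)$;
- closed arcs $J_j\subset\partial U$, each of diameter at most $11$.

Put $A=\bigcup_jJ_j$. In this section open paths use only tiles of $U$. Call $J_j$ *pivotal* if some point $x$ with $|x|\ge R$ is joined to $A$ by an open path, and every such path comes within distance $\kappa_0$ of $J_j$.

**Proposition 2.** *There are constants $c_0,\kappa_0>0$, depending only on the model, with the following property. For every $R\ge2$ and $\varepsilon>0$, if $\delta$ is small enough, then every $R$-domain with $m\ge 1$ satisfies*
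$$\sum_{j=1}^mP(J_j\text{ is pivotal})\ \ge\ \frac{c_0}{m}\,P\big(A\leftrightarrow\partial B(0,R)\big)-\varepsilon .$$

**Proof.** The inequality is trivial when $m>c_0/\varepsilon$. It therefore suffices to fix $R$ and $m$, take any sequence of $R$-domains $U_n$ with $\delta_n\to0$, and show that along a subsequence
$$\liminf_n\sum_jP(J_j\text{ is pivotal})\ge \frac{c_0M}m,\qquad M=\lim_nP\big(A\leftrightarrow\partial B(0,R)\big). \tag{2}$$
In this proof, $c$ and $C$ depend only on the model.

Let $\psi_n:\mathbb D\to U_n$ be conformal, with $\psi_n(0)=\infty$. It extends to a homeomorphism of the closures. The capacity $\mathrm{cap}_n=\lim_{z\to0}|z\psi_n(z)|$ lies in $[1,R/2]$. Pass to a subsequence along which $M$ exists, $\mathrm{cap}_n\to\mathrm{cap}$, the maps $\psi_n$ converge locally uniformly to a conformal map, and the arcs $\psi_n^{-1}(J_j)$ converge.

Pull the colouring back to $\overline{\mathbb D}$. Write $P_n$ for its law and $A_n=\psi_n^{-1}(A)$.

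**Step 1: boundary arms.** For $\zeta\in\partial\mathbb D$ and $0<u<u'\le1/2$, let
$$T(\zeta;u,u')=\{z\in\overline{\mathbb D}:u\le|z-\zeta|\le u'\}.$$
We claim that there is a function $\chi$, depending only on the model, with $\chi(x)\to0$ as $x\to\infty$, such that for either colour
$$\limsup_n\ \sup_\zeta\ P_n\big(T(\zeta;u,u')\text{ is crossed radially}\big)\le\chi(u'/u). \tag{3}$$

This is a length–area argument, as in [KS]. Let $d$ be the infimum of the diameters of the arcs $\psi_n(\overline{\mathbb D}\cap\partial B(\zeta,t))$ over $u\le t\le u'$. For fixed $u,u'$, it is bounded below uniformly in $\zeta$ and large $n$.

Suppose the image of a radial crossing has diameter $D$. Each of these arcs meets that image, so each has length at least $d/2$ inside one fixed disc of radius $D+d$. Cauchy–Schwarz in polar coordinates gives
$$\frac{d^2}{4\pi}\log(u'/u)\le\pi(D+d)^2.$$
Thus $D/d$ is large when $u'/u$ is large. Every crossing meets a fixed arc of diameter at most $2d$, so the one-arm bound in (I1) proves (3).

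Fix $\lambda\ge2$ with $\chi(\lambda)\le1/3$. Discard the limit arcs that are single points, and cut each remaining limit arc into $\lceil16\pi\lambda\rceil$ equal parts. This gives arcs $I_1,\dots,I_{m'}$, with $m'\le Cm$, midpoints $\zeta_i$ and lengths $\ell_i\le1/(8\lambda)$. Let $A_\infty$ be their union.

**Step 2: removing the rough boundary.** Let $\gamma,\gamma'\subset B(0,1/4)$ be analytic Jordan curves around $0$, with $\gamma$ strictly inside $\gamma'$. We claim that
$$\limsup_nP_n(A_n\leftrightarrow\gamma)\le\Pi(A_\infty,\gamma'). \tag{4}$$

The set $A_n\setminus A_\infty$ lies within distance $o(1)$ of a fixed finite set. By (3), it is joined to $\gamma$ with probability $o(1)$. If $m'=0$, this and RSW gluing give $M=0$, and (2) holds. So assume $m'\ge1$.

Fix $I=I_i$ and $r<1$ close to $1$. Let $\mathcal C$ be the union of $rI$ and all open paths in $r\overline{\mathbb D}$ starting on $rI$. Suppose $\mathcal C\cap\gamma=\emptyset$. Condition on $\mathcal C$ and on the colours of the tiles meeting it. The other tiles keep their original law.

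Let $\Omega$ be the component of $r\overline{\mathbb D}\setminus\mathcal C$ containing $\gamma$. Since $\mathcal C$ is connected, $\Omega$ meets $r\partial\mathbb D$ in at most one arc, and this arc is disjoint from $rI$. No open path can enter $\mathcal C$ from within $\Omega$, by the definition of $\mathcal C$. So if the arc is empty, then $I\not\leftrightarrow\gamma$.

Otherwise, let the arc have endpoints $r\zeta$ and $r\zeta'$. Every open path from $\gamma$ to $I\cup\mathcal C$ must meet one of the radial segments $[r\zeta,\zeta]$ and $[r\zeta',\zeta']$. Stop such a path when it first comes within distance $2(1-r)$ of $\{\zeta,\zeta'\}$.

For large $n$, tiles meeting $\mathcal C$ have pulled-back diameter less than $1-r$. The stopped path therefore uses none of them, since otherwise it could be continued to $\mathcal C$ without meeting the two segments. By (3),
$$\limsup_nP_n\big(I\leftrightarrow\gamma,\ \ rI\not\leftrightarrow\gamma\text{ in }r\overline{\mathbb D}\big)\le2\chi\Big(\frac1{4(1-r)}\Big).$$

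For $r$ close to $1$, the curve $r\gamma'$ surrounds $\gamma$. Applying (I3) to $f_n(z)=\psi_n(rz)$ gives
$$\limsup_nP_n(rA_\infty\leftrightarrow\gamma\text{ in }r\overline{\mathbb D})\le\Pi(A_\infty,\gamma').$$
Sum the errors over $i$ and let $r\uparrow1$ to obtain (4).

**Step 3: a flow that is slow near every arc.** Put $a_i=(1-\ell_i)\overline{\zeta_i}$ and
$$F(z)=\frac1{m'}\sum_{i=1}^{m'}\frac{1+a_iz}{1-a_iz}.$$
On a disc slightly larger than $\overline{\mathbb D}$, every summand is holomorphic with positive real part. Also $F(0)=1$.

Let $\varphi_t$, $t\ge0$, be the flow of
$$\dot z=-z/F(z).$$
Along the flow, $\frac d{dt}\log|z|=-\operatorname{Re}(1/F)<0$. Hence, for $t>0$, the map $\varphi_t$ is conformal near $\overline{\mathbb D}$, fixes $0$, and maps $\overline{\mathbb D}$ into $\mathbb D$.

On $N_i=\overline{\mathbb D}\cap B(\zeta_i,2\ell_i)$, the $i$th summand alone gives
$$|F(z)|\ge\frac1{m'}\,\frac{1-|a_iz|^2}{|1-a_iz|^2}\ge\frac1{m'}\,\frac{\ell_i}{(3\ell_i)^2}.$$
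So the speed of the flow in $N_i$ is at most $9m'\ell_i$. With $s=1/(18m')$, it follows that
$$\varphi_{2s}(I_i)\subset N_i\qquad\text{for every }i. \tag{5}$$

Near $0$, on the other hand, the flow contracts at a rate of order one. Let $\rho=\mathrm{cap}/(2R)\le1/4$ and $\gamma_t=\varphi_t(\rho\,\partial\mathbb D)$. These curves are strictly nested. On $B(0,1/4)$, Harnack's inequality and Koebe's growth theorem for $1/\psi_n$ give
$$\tfrac35\le\operatorname{Re}(1/F)\le\tfrac53,\qquad \tfrac9{16}\le|z\psi_n(z)|/\mathrm{cap}_n\le\tfrac{25}{16}.$$
Consequently, for large $n$,
$$\psi_n(\gamma_t)\subset\{x:\ Re^{t/2}\le|x|\le4Re^{2t}\}. \tag{6}$$

**Step 4: near misses.** Pass to a further subsequence so that $h(t)=\lim_nP_n(A_n\leftrightarrow\gamma_t)$ exists for $t=1,1+s,\dots,10$.

By (6), $\psi_n(\gamma_1)\subset B(0,30R)$. Gluing with an open circuit in $B(0,R)\setminus B(0,2R/3)$ and an open radial crossing gives $h(1)\ge cM$.

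The curve $\psi_n(\gamma_{10})$ lies outside $B(0,80R)$. With probability at least $c$, no open path crosses the annulus of radii $40R$ and $80R$. By independence, $h(10)\le(1-c)h(1)$.

There are $162m'$ steps between $1$ and $10$, so for one of these values of $t$,
$$h(t)-h(t+s)\ge cM/m .$$
Put $H'=\{A_n\leftrightarrow\gamma_{t+s}\}$ and $E_i=\{N_i\leftrightarrow\gamma_{t+s}\}$. Apply (I3) to $f_n=\psi_n\circ\varphi_{2s}$. Since $\varphi_{2s}(\gamma_{t-s})=\gamma_{t+s}$, statements (5) and (4) give
$$\liminf_nP_n\Big(\bigcup_iE_i\Big)\ge\Pi(A_\infty,\gamma_{t-s})\ge h(t).$$
As $P_n(H')\to h(t+s)$, we conclude that
$$\liminf_n\sum_iP_n(E_i\setminus H')\ge cM/m. \tag{7}$$

**Step 5: from near misses to pivotal arcs.** Let $N_i'=\overline{\mathbb D}\cap B(\zeta_i,4\lambda\ell_i)$, which lies in $\{|z|\ge1/2\}$. Let $G_i$ be the increasing event that $N_i'$ contains:

- an open crosscut around $\zeta_i$ in $T(\zeta_i;2\ell_i,2\lambda\ell_i)$;
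- an open crosscut around $\zeta_i$ in $T(\zeta_i;\ell_i/(4\lambda),\ell_i/4)$;
- an open path crossing both of these half-annuli radially.

By (3) and duality, each crosscut exists with probability at least $1/2$ for large $n$. The radial segment above $\zeta_i$ from depth $\ell_i/(8\lambda)$ to depth $3\lambda\ell_i$ has bounded hyperbolic length. Koebe distortion and RSW therefore give the third path with probability at least $c$. By Harris, $P_n(G_i)\ge c$.

The smaller crosscut ends on $A_n$ for large $n$, so $E_i\cap G_i\subset H'$.

Let $Z_i$ be the event that $H'$ fails once all tiles meeting $N_i'$ are deleted. It contains the complement of $H'$ and depends only on the other tiles. Conditioning on those other tiles and using Harris,
$$P_n(H'\cap Z_i)\ge P_n(G_i)\,P_n(E_i\cap Z_i)\ge c\,P_n(E_i\setminus H'). \tag{8}$$

It remains to show that on $H'\cap Z_i$ the arc $J_j$ from which $I_i$ came is pivotal. For large $n$, the middle half of $I_i$ is mapped into $J_j$. Consider any path from $N_i'$ to $B(0,1/4)$. This path and the middle half of $I_i$ both have diameter at least $c\ell_i$, and they are at distance at most $4\lambda\ell_i$. By the Loewner property of the disc [H, Ch. 8], their extremal distance in $\mathbb D$ is at most $C$.

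If the image of the path stayed at distance at least $\kappa_0-1$ from $J_j$, that extremal distance would be at least $\frac1{2\pi}\log\frac{\kappa_0-1}{11}$. Choose $\kappa_0$ so large that this is impossible.

On $Z_i$, every open path from $A_n$ to $\gamma_{t+s}$ meets a tile that meets $N_i'$. Its image therefore comes within distance $\kappa_0$ of $J_j$. By (6), $J_j$ is pivotal on $H'\cap Z_i$. Each $j$ corresponds to at most $C$ indices $i$, so (7) and (8) give (2). ∎

## 4. Two moment estimates

The quantity we renormalise is the following. Consider integer-valued functions $f$ on the open tiles meeting $B(z,12r)$ that differ by at most $1$ on adjacent tiles. Call an open tile *relevant* if it meets $B(z,r)$ and its cluster is not contained in $B(z,12r)$. Define
$$W(z,r)=\max_f\ \#\{f(T):T\text{ relevant}\}.$$
This depends only on the tiles meeting $B(z,12r)$.

Fix an integer $p\ge2$ and $\eta\in(0,1/10)$. Let $L$ be large, and then let $\delta$ be small depending on $L$. From now on constants may depend on $p$ and $\eta$, but not on $L$ or $\delta$. A *grid point* is a point of $\mathbb Z+i\mathbb Z$, and sums over $z$ run over grid points. Put
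$$W_z=W(z,1),\qquad w=\max\Big(1,\ \sup_{x\in\mathbb C}\|W(x,1)\|_p\Big),\qquad b=(\log L)^2,\qquad\kappa=\kappa_0+40 .$$

**Lemma 3.** *For $i\in\{1,4\}$ and $1\le\ell\le\ell'$,*
$$\big\|\#\{z:\ |z|\le\ell',\ \mathcal A_i(z;\kappa,\ell)\text{ occurs}\}\big\|_{2p}\le C(\ell')^2\,\ell^{-\alpha_i+\eta}.$$

**Proof.** This is the standard spanning-tree estimate; compare [Ki]. Put $\alpha=\alpha_i-\eta\in(0,2)$ and $N=2p$. By Minkowski's inequality, it suffices to prove the bound $C\ell^{2-\alpha}$ for grid points in a set of diameter at most $\ell$.

Given $z_1,\dots,z_N$ in that set, let $d_1\le\dots\le d_{N-1}$ be the edge lengths of a minimal spanning tree. Put $d_0=0$, $d_N=\ell$ and $\hat d_a=\max(d_a,1)$.

For $0\le a<N$, the $a$ shortest edges split the points into $N-a$ groups. The groups have diameter at most $Nd_a$ and mutual distance at least $d_{a+1}$. Around one point of each group, take the annulus of radii $(N+\kappa)\hat d_a$ and $d_{a+1}/3$, if it is nonempty. Over all $a$, these annuli meet disjoint sets of tiles.

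By (I2), the probability that all $N$ arm events occur is at most
$$C\prod_{a=0}^{N-1}(\hat d_a/\hat d_{a+1})^{\alpha(N-a)}=C\ell^{-\alpha}\prod_{a=1}^{N-1}\hat d_a^{-\alpha}.$$
Summing over labelled trees and over positions gives $C\ell^{N(2-\alpha)}$. ∎

**Lemma 4.** *Let $\mathcal Q$ be any random set of grid points in $B(0,5L)$, depending arbitrarily on the colouring. Then*
$$\Big\|\sum_{z\in\mathcal Q}W_z\Big\|_p\le CL^{2/p}\big(1+\|\#\mathcal Q\|_{2p}\big)w .$$
*In particular, if an event $\mathcal N$ has probability at most $3L^{-4p}$, then*
$$\Big\|1_{\mathcal N}\sum_{|z|\le5L}W_z\Big\|_p\le CL^{2/p}w. \tag{9}$$

**Proof.** With $z,z'$ ranging over grid points of $B(0,5L)$, let
$$W'=\max_zW_z,\qquad W''=\max_{|z-z'|>25}\min(W_z,W_{z'}).$$
All but $C$ of the $W_z$ are at most $W''$. So the sum is at most $CW'+\#\mathcal Q\cdot W''$.

Clearly $\|W'\|_p\le CL^{2/p}w$. By independence,
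$$E[(W'')^{2p}]\le\sum_{|z-z'|>25}E[W_z^p]\,E[W_{z'}^p]\le CL^4w^{2p}.$$
Cauchy–Schwarz gives the first claim. For (9), take $\mathcal Q$ to be all grid points of $B(0,5L)$ on $\mathcal N$, and empty otherwise. ∎

## 5. Growing the chemical ball

In this section we declare the tiles meeting $B(0,1)$ open. The variables $W_z$ and $K$, and the arm events, still refer to the original colouring.

*Level $0$* consists of these tiles together with all open tiles joined to them through open tiles meeting $B(0,30)$. *Level $k$* consists of the open tiles at chemical distance $k$ from level $0$. Let $\tau$ be the first level containing a tile not contained in $B(0,4L)$. Let
$$H=\{0\leftrightarrow\partial B(0,10L)\}.$$

**Proposition 5.** *For $L$ large and then $\delta$ small, $\ \|\tau1_H\|_p\le Cb\,L^{\beta+\eta+2/p}\,w$.*

For $k\ge1$, let $\mathcal F_k$ be generated by revealing levels $0,\dots,k-1$ and all their neighbours. This determines level $k$. For $1\le k<\tau$, call a grid point $z$ *active at time $k$* if $B(z,1)$ meets level $k$. Define
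$$v_k=\#\{\text{active }z\},\qquad X_k=\#\{\text{active }z:\ \mathcal A_4(z;\kappa,|z|/2)\text{ occurs}\}.$$
Set both to $0$ for $k\ge\tau$.

A tile of level $k\ge1$ belongs to an original cluster of diameter at least $28$. Hence each $z$ is active at most $W_z$ times: take $f$ to be the level, and $0$ on clusters without a level. An active point also satisfies $\mathcal A_1(z;\kappa,|z|/2)$.

Apply Lemma 3 on dyadic ranges of $|z|$, and then Lemma 4. This gives
$$\Big\|\sum_kv_k\Big\|_p\le CL^{91/48+\eta+2/p}w,\qquad\Big\|\sum_kX_k\Big\|_p\le CL^{3/4+\eta+2/p}w. \tag{10}$$

To use Proposition 2, we must replace level $k$ by a small number of open arcs. The construction is similar to the flower domains of [DM]. Put $K^*=\max_{|z|\le5L}K(z,1)$.

**Lemma 6.** *On $\{v_k\ge1\}$, one can explore further tiles to obtain a $\sigma$-field $\mathcal G_k\supset\mathcal F_k$ and a $\mathcal G_k$-measurable $10L$-domain $(U;J_1,\dots,J_m)$, possibly with $m=0$, such that:*

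1. *Given $\mathcal G_k$, the tiles of $U$ have their original law.*
2. *Every point of $A=\bigcup_j J_j$ is joined to $0$ by an open path. Every open path from $0$ to a point of $U$ ends with a path that starts on $A$ and uses only open tiles of $U$.*
3. *Each $J_j$ is assigned, $\mathcal G_k$-measurably, to an active point $z$ with $J_j\subset B(z,25)$. At most $C_1K^*$ arcs are assigned to any one point.*

**Proof.** *The exploration.* Let $\mathcal B$ be the union of levels $0,\dots,k-1$. An *interface edge* is a side shared by an open and a closed tile. Each vertex of the tiling lies on either zero or two interface edges.

Consider each interface edge that is not contained in $\mathcal B$ but has an endpoint $v\in\mathcal B$. The open tile along it has level $k$. Follow the interface from $v$ along this edge until it returns to $\mathcal B$, or first reaches a vertex at distance at least $10$ from $v$. Let $\Gamma$ be the union of $\mathcal B$ and all these curves. Call the loose ends of $\Gamma$ *tips*.

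Reveal exactly the tiles meeting $\Gamma$. Their colours determine $\Gamma$, so the other tiles keep their original law. Let $U$ be the component of $\infty$ in the complement of the revealed tiles. It is a Jordan domain, because the revealed set is connected and three tiles meet at each vertex. Also $B(0,1)\subset U^c\subset B(0,5L)$.

Let $A$ be the union of those edges of $\partial U$ whose revealed tile is open. Every revealed open tile is connected to $\mathcal B$, so statements 1 and 2 hold.

*Cutting $A$ into arcs.* Walk once around $\Gamma$ on its outside, listing the tiles met. Each tile occurs at most $16$ times in this cyclic list, once for each edge or tip it touches.

A change of colour in the list requires an interface edge leaving $\Gamma$. By construction, this happens only at a tip. A maximal run of open tiles therefore either contains the whole open side of a curve ending at a tip, or goes all the way around $\Gamma$. In both cases its diameter is at least $10$. Cut each run into consecutive *pieces* of diameter between $5$ and $11$.

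For each revealed tile with an edge on $\partial U$, choose one contact point with $\Gamma$. Join the midpoints of its edges on $\partial U$ to that point by straight segments. These segments do not cross. They therefore define a map from the edges of $\partial U$ to the list that preserves colour and cyclic order. The nonempty preimages of the pieces are thus arcs $J_j$ of diameter at most $11$, and their union is $A$.

*Counting the arcs.* Every open tile in the list is within distance $11$ of level $k$. So each piece lies in $B(z,25)$ for some active $z$. Assign it to the first such $z$ in a fixed ordering.

Each piece assigned to $z$ crosses the annulus of radii $1$ and $2$ around some grid point $z'\in B(z,26)$. By Menger's theorem, some set of $K(z',1)$ tiles meets all open crossings of that annulus. Each tile lies in at most $16$ pieces, which proves statement 3. ∎

**Proof of Proposition 5.** Suppose that $J_j$ is pivotal and is assigned to $z$. By statement 2 of Lemma 6, $H$ occurs. Moreover, some point $x$ with $|x|\ge10L$ is joined to $0$, and every open path from $0$ to $x$ meets $B(z,\kappa-1)$.

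If $|z|/2>\kappa$, the initial and final portions of such a path both cross the annulus of radii $\kappa$ and $|z|/2$ around $z$. They cannot be joined inside that annulus. Thus $\mathcal A_4(z;\kappa,|z|/2)$ occurs, and $z$ is counted by $X_k$.

Let $\mathcal T=\{C_1K^*\le b\}$. The event that at most $b$ arcs are assigned to each point is $\mathcal G_k$-measurable and contains $\mathcal T$. On that event, $m\le bv_k$, and the number of pivotal arcs is at most $bX_k1_H$. Apply Proposition 2 given $\mathcal G_k$, and then average. On $\{v_k\ge1\}$ we get
$$b\,E[X_k1_H\mid\mathcal F_k]\ \ge\ \frac{c_0}{bv_k}\,P(H\cap\mathcal T\mid\mathcal F_k)-\varepsilon. \tag{11}$$
Here $\varepsilon$ is as small as we like once $\delta$ is small.

Put $\theta=L^{-4p}$ and
$$\mathcal E=\big\{P(H\mid\mathcal F_k)\ge2\theta\ \text{ and }\ P(\mathcal T^c\mid\mathcal F_k)\le\theta\ \text{ for all }k\big\}.$$
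By (I1), $P(\mathcal T^c)\le CL^2e^{-cb}\le\theta^2$ for large $L$. Optional stopping and the maximal inequality give $P(H\setminus\mathcal E)\le3\theta$. On $H$ we have $\tau-1\le\sum_{|z|\le5L}W_z$, so (9) yields
$$\|(\tau-1)1_{H\setminus\mathcal E}\|_p\le CL^{2/p}w. \tag{12}$$

Let $Q=P(\,\cdot\mid H)$. On $\mathcal E$,
$$P(H\cap\mathcal T\mid\mathcal F_k)\ge\tfrac12P(H\mid\mathcal F_k)\ge\theta .$$
Since $v_k\le CL^2$, we can choose $\varepsilon$, depending only on $L$ and $p$, to be at most half of the first term on the right of (11). Dividing (11) by $bP(H\mid\mathcal F_k)$ gives
$$E_Q[X_k\mid\mathcal F_k]\ge\frac{c_0}{4b^2v_k}\qquad\text{on }H\cap\mathcal E,\quad1\le k<\tau .$$

Put $Y=\sum_kE_Q[X_k\mid\mathcal F_k]$. On $H\cap\mathcal E$, Cauchy–Schwarz gives
$$(\tau-1)^2\le\Big(\sum_{1\le k<\tau}v_k\Big)\Big(\sum_{1\le k<\tau}\frac1{v_k}\Big)\le Cb^2\,Y\sum_kv_k .$$

The dual form of Doob's maximal inequality states that, for nonnegative variables $X_k$,
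$$\|Y\|_{L^p(Q)}\le p\,\Big\|\sum_kX_k\Big\|_{L^p(Q)}.$$
Multiplying by $P(H)^{1/p}$ gives $\|Y1_H\|_p\le p\|\sum_kX_k\|_p$. By (10),
$$\|(\tau-1)1_{H\cap\mathcal E}\|_p\le Cb\,\Big\|\sum_kv_k\Big\|_p^{1/2}\Big\|\sum_kX_k\Big\|_p^{1/2}\le Cb\,L^{\beta+\eta+2/p}w .$$
Together with (12), this proves the proposition. ∎

## 6. Renormalisation

**Proposition 7.** *For $L$ large and then $\delta$ small, $\ \|W(0,L)\|_p\le L^{\beta+2\eta+4/p}\,w$.*

**Proof.** Let $\tau_z$ and $H_z$ be defined as in Section 5, with centre $z$ in place of $0$. Put $\ell=L^{3/5}$. Call a grid point $z\in B(0,L+1)$ *bad* if $\mathcal A_4(z;\kappa,\ell)$ occurs, and *good* otherwise.

Let $f$ be a function as in the definition of $W(0,L)$. On relevant tiles that meet $B(z,1)$ for some bad $z$, it takes at most $\sum_{z\text{ bad}}W_z$ values.

Every other relevant tile $T$ meets $B(z,1)$ for some good $z$, and $H_z$ occurs. There is then a chain of $\tau_z$ originally open tiles, one from each level $1,\dots,\tau_z$ around $z$. It starts in $B(z,31)$ and leaves $B(z,4L)$.

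Since $z$ is good, $T$ is joined to the first tile of this chain inside $B(z,\ell)$. Along the connection $f$ takes at most $C\ell^2\max_{|z'|\le5L}W_{z'}$ values, and it changes by at most $1$ at each step. Thus $|f-f(T)|\le\Delta$ on the whole chain, where
$$\Delta=\Big\lceil C\ell^2\max_{|z|\le5L}W_z\Big\rceil+\max_{|z|\le L+1}\tau_z1_{H_z}.$$

Each such chain crosses the annulus of radii $5L/4$ and $5L/2$ around $0$. Chains coming from values $f(T)$ that differ by more than $2\Delta$ are disjoint. Therefore
$$W(0,L)\le\sum_{z\text{ bad}}W_z+(2\Delta+1)\,K(0,5L/4).$$

By Lemmas 3 and 4, the first term has $L^p$ norm at most $CL^{5/4+\eta+2/p}w$. By Proposition 5,
$$\|\Delta\|_p\le CL^{2/p}\big(L^{6/5}+bL^{\beta+\eta+2/p}\big)w .$$
The event $\{K(0,5L/4)>b\}$ has probability at most $L^{-4p}$ for large $L$. On it we use the bound $W(0,L)\le\sum_{|z|\le5L}W_z$ together with (9).

Since $6/5<5/4<\beta$, these estimates give
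$$\|W(0,L)\|_p\le Cb^2L^{\beta+\eta+4/p}w.$$
Finally, take $L$ so large that $Cb^2\le L^\eta$. ∎

**Proof of Theorem 1.** Return to the unscaled lattice. Put
$$w(r)=\max\Big(1,\ \sup_{x\in\mathbb C}\|W(x,r)\|_p\Big),\qquad \beta'=\beta+2\eta+4/p .$$
Fix $L$ as in Proposition 7. Rescaling by $1/r$ shows that $w(Lr)\le L^{\beta'}w(r)$ for all large $r$. Since $w(r)\le Cr^2$ for $r\ge1$, iteration gives
$$w(r)\le Cr^{\beta'}\qquad(r\ge1).$$

Fix an open tile $T_0$ of $\Lambda_n$. Let $f$ be the chemical distance from $T_0$ within $\Lambda_n$, set to $0$ on the other clusters. The maximum of $f$ is at most the number of values it takes on the cluster of $T_0$.

Take a Whitney cover of $\Lambda_n\setminus T_0$. Apart from $O(n)$ tiles near $\partial\Lambda_n\cup T_0$, the box is covered by discs $B(z,r)$ with these properties:

- $r\in[1,n]$ is dyadic and $z\in r(\mathbb Z+i\mathbb Z)$;
- all tiles meeting $B(z,12r)$ lie in $\Lambda_n$ and differ from $T_0$;
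- there are $O(n/r)$ discs for each $r$.

Every tile of the cluster of $T_0$ that meets such a disc is relevant for it. Hence, uniformly in $T_0$,
$$D_n\le Cn+C\sum_{r\text{ dyadic},\ r\le n}\ \frac nr\ \max_{z\in r(\mathbb Z+i\mathbb Z)\cap\Lambda_n}W(z,r).$$
Each maximum has $L^p$ norm at most $Cn^{2/p}r^{\beta'}$. As $\beta'>1$, we obtain
$$\|D_n\|_p\le Cn^{\beta+2\eta+6/p}.$$
Here $\eta$ is arbitrarily small and $p$ is arbitrarily large. Since $L^p$ norms increase with $p$, the theorem follows. ∎
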